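\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\pos}{\mathrm{pos}}

\title{A $(2+\eps)$-approximation algorithm for weighted flow time\\ on a constant number of machines in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider jobs with release times on identical parallel machines, with preemption and migration, and minimize the sum of their weighted flow times. On one machine this problem has a PTAS. Already on two machines, it has been open whether a constant approximation ratio is possible in polynomial time, a question raised by Armbruster, Rohwedder, and Wiese [SODA 2024].

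We give a polynomial time $(2+\eps)$-approximation algorithm for every constant number of machines. For unit weights we also obtain a $(1+\eps)$-approximation in quasi-polynomial time when the number of machines is part of the input. There, the previous guarantee was the logarithmic ratio of Leonardi and Raz [STOC 1997]. Neither result needs any bound on the input numbers.

The geometric covering formulations used for one machine are not available here, since feasibility on several machines cannot be tested one interval at a time. We show instead that a schedule which is stable under pairwise exchanges splits recursively into intervals that each contain only few partially processed jobs. We then construct a near-optimal schedule for which the remaining jobs of each such interval can be specified with logarithmically many bits.
\end{abstract}

\section{Introduction}

We are given $m$ identical machines and a set $J$ of $n$ jobs. Job $j$ has a processing time (or size) $p_j\in\mathbb N$, a release time $r_j\in\mathbb N_0$, and a weight $w_j\in\mathbb N$. It must be processed for $p_j$ time units, starting no earlier than $r_j$. It may be interrupted at any moment and resumed on any machine, but it cannot use two machines at once. If it completes at time $C_j$, its \emph{flow time} is $C_j-r_j$. The \emph{weighted flow time} problem asks to minimize $\sum_j w_j(C_j-r_j)$, and \emph{total flow time} is the case of unit weights. The approximability of preemptive flow time is one of the ten open problems collected by Schuurman and Woeginger~\cite{SW}.

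For one machine there is by now a rich theory. Bansal and Pruhs~\cite{BP} gave an $O(\log\log P)$-approximation, where $P$ is the ratio of the largest to the smallest size. It applies to the general scheduling problem (GSP), in which each job has an arbitrary non-decreasing cost function. For weighted flow time, Batra, Garg, and Kumar~\cite{BGK} obtained a constant ratio in pseudopolynomial time, and Feige, Kulkarni, and Li~\cite{FKL} made the running time polynomial. The ratio was then reduced to $2+\eps$~\cite{RW} and to $1+\eps$~\cite{ARW23}. Our starting point is the recent work of Armbruster, Rohwedder, and Wiese~\cite{ARW25}, who reach $2+\eps$ for GSP in quasi-polynomial time if the sizes are quasi-polynomially bounded.

All these results use that deadlines can be met on one machine if and only if no time interval is overloaded. On two machines this is false. A job cannot make use of two machines that are idle at the same moment, and so one has to test arbitrary \emph{unions} of intervals. Accordingly, much less is known. For constant $m$ there are quasi-polynomial time approximation schemes (QPTASs) for suitably bounded input data, without migration~\cite{Bansal} and with migration~\cite{ARW24}. In~\cite{ARW24}, two or constantly many machines are singled out as the next case to solve, with the remark that no polynomial time $O(1)$-approximation is known. If $m$ is part of the input, then even for unit weights we know of no improvement, in polynomial or quasi-polynomial time, on the ratio $O(\log\min\{n/m,P\})$ of the shortest remaining processing time rule~\cite{LR}.

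\subsection{Our contribution}

Our main result answers the question from~\cite{ARW24} for identical machines, with a ratio that does not depend on~$m$.

\begin{theorem}\label{thm:main}
For all constants $m\in\mathbb N$ and $\eps>0$, weighted flow time on $m$ identical machines has a polynomial time $(2+\eps)$-approximation algorithm.
\end{theorem}

For unit weights we can handle any number of machines, and the ratio becomes $1+\eps$.

\begin{theorem}\label{thm:total}
Total flow time on identical machines, with $m$ part of the input, has a $(1+\eps)$-approximation algorithm whose running time is $2^{O(\log^6(n/\eps)/\eps^3)}$ times a polynomial in the input length. There is a constant $c$ such that the running time is polynomial whenever $m\ge c\log^5(n/\eps)/\eps^3$.
\end{theorem}

In particular, total flow time with migration is not $\mathsf{APX}$-hard unless $\mathsf{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{poly}(\log n)})$. We leave open whether Theorem~\ref{thm:main} can be improved to a PTAS, and whether Theorem~\ref{thm:total} holds in polynomial time for all $m$.

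The algorithm for Theorem~\ref{thm:main} is a dynamic program over time intervals. On one machine, we may assume that a job never runs while a more urgent job waits. On several machines such inversions are unavoidable. However, an exchange argument shows that if $k$ runs while a more urgent job $j$ waits, then from this moment on $k$ runs whenever $j$ does. A chain of such pairs has length at most $m$. We use this to split the time axis recursively. In each resulting interval, all but $3m+1$ jobs are processed completely or not at all, and the completely processed jobs are determined by $O(m)$ thresholds on release times and deadlines.

The algorithm does not know the deadlines, so it has to guess which jobs lie below such a threshold. We construct near-optimal deadlines for which there are only polynomially many candidates. First, we make similar jobs finish roughly in the order of their release. A job that stays in the system while many similar jobs pass is completed early, and its remaining work is handed along two chains of more recent jobs. This is the only step in which we lose a factor of $2$. Then we classify the points in time into levels by their total weight of unfinished jobs. During a period of a high level, all older jobs can be postponed and forgotten, and the jobs that are light for this level need only a coarse description. Altogether, $O(\log n)$ bits suffice.

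For Theorem~\ref{thm:total}, the same dynamic program handles polylogarithmically many machines. For more machines we round a linear program. Independent rounding causes small overloads, which can add up over a long busy period. We therefore take a small random fraction of the jobs out of the rounded solution and let them absorb the fluctuations. At any time this leaves about $\eps m$ additional jobs unfinished, which is affordable because a job waits only when $m$ other jobs run.

\subsection{Other related work}

Total flow time is $\mathsf{NP}$-hard on two machines~\cite{DLY}. For the model without migration, see the overview in~\cite{BK}. It lists a polynomial inapproximability bound for weighted flow time~\cite{CK} and an almost logarithmic one for total flow time~\cite{GKM} (following~\cite{GK}), both on identical machines. By Theorem~\ref{thm:total}, no bound of the latter kind holds with migration unless $\mathsf{NP}$ has quasi-polynomial time algorithms. For equal release times, GSP on parallel machines was studied by Moseley~\cite{Moseley}, and Bansal and Batra~\cite{BB} obtained a constant ratio. Online, weighted flow time has no constant competitive ratio~\cite{BC,Lindermayr}.

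Several of our ingredients have precursors on one machine. Dynamic programs over intervals and deadline thresholds go back to Lawler~\cite{Lawler}. Describing unfinished jobs class by class is the approach of~\cite{CK,Bansal}, and spending $O(1)$ bits per density class on average is an idea from~\cite{BGK}. Our reduction to bounded data uses the overlapping size ranges of~\cite{FKL,RW}, with a different argument for merging the solutions.

\section{Algorithmic framework}

We assume that $1/\eps\ge 8$ is an integer, that $n>m$, and that $J=\{1,\dots,n\}$ with $r_1\le\dots\le r_n$. The words \emph{earlier}, \emph{later}, and \emph{last} for jobs refer to this order. We prove ratios with errors $O(\eps)$, and the theorems follow by rescaling $\eps$. The notation $O(\cdot)$ hides absolute constants unless it has a subscript.

A \emph{slotted instance} has integral sizes and release times and the horizon $T:=\max_j r_j+\sum_j p_j$. \emph{Slot} $t$ is the interval $[t,t+1)$. A \emph{slot schedule} chooses for each slot $t\in\{0,\dots,T-1\}$ a set $R_t$ of at most $m$ released jobs, such that each job $j$ is chosen $p_j$ times. Job $j$ is \emph{alive} in slot $t$ if $r_j\le t<C_j$. It \emph{waits} there if it is alive and $j\notin R_t$. It is \emph{started} in slot $t$ if it ran in an earlier slot. The instance is \emph{normalized} if all weights are powers of $1+\eps$ in $[1,2T^2/\eps]$.

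\begin{lemma}\label{lem:reduction}
Fix $m$ and $\eps$. If on normalized slotted instances the best slot schedule can be $\alpha$-approximated in time polynomial in $T$, then weighted flow time has a polynomial time $(1+O(\eps))\alpha$-approximation algorithm.
\end{lemma}

We express urgency by keys. A system of \emph{keys} for a slot schedule gives each job $j$ a positive integer $\kappa_j(t)$ in each slot $t$ in which it is alive. No value is ever used by two different jobs. Moreover, $\kappa_j(t+1)\le\kappa_j(t)$, with equality if $j$ waits in $t$. We write $\kappa_j:=\kappa_j(r_j)$.

\begin{defn}\label{def:structured}
Let $\F$ be a family of subsets of $J$ with $J\in\F$. A slot schedule is \emph{$\F$-structured} if it has keys with the following properties.
\begin{enumerate}
\item[(S1)] If $j$ waits in slot $t$, $k\in R_t$, and $\kappa_j(t)<\kappa_k(t)$, then $k$ runs in every slot after $t$ in which $j$ runs.
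\item[(S2)] For each value $x$ that occurs as a key of a job $k$, there is an integer $s_x\in[0,r_k]$ such that no job released before $s_x$ is alive in a slot $t\ge s_x$ with a key of at most $x$, and
\[L_x:=\{j: r_j\ge s_x,\ \kappa_j\le x\}\in\F.\]
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:dp}
Given a slotted instance and $\F$, we can compute in time $(T|\F|)^{O(m)}$ a slot schedule that costs no more than any $\F$-structured schedule.
\end{lemma}

\begin{lemma}\label{lem:structure}
Given a normalized slotted instance, we can compute in time $T^{O_{m,\eps}(1)}$ a family $\F$ such that some $\F$-structured schedule costs at most $2+O(\eps)$ times as much as the best slot schedule.
\end{lemma}

Lemmas~\ref{lem:reduction}, \ref{lem:dp}, and~\ref{lem:structure} together imply Theorem~\ref{thm:main}. We prove them in Sections~\ref{sec:reduction}, \ref{sec:dp}, and~\ref{sec:structure}. Theorem~\ref{thm:total} is proved in Section~\ref{sec:total}.

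\section{Reduction}\label{sec:reduction}

We use the following consequence of Horn's flow formulation~\cite{Horn} and McNaughton's rule~\cite{McN}. We write $p(S):=\sum_{j\in S}p_j$, and similarly $w(S)$.

\begin{lemma}\label{lem:flow}
Deadlines $d_j$ can be met if and only if every $S\subseteq J$ satisfies
\[p(S)\le\capa(S):=\int\min\bigl\{m,\ |\{j\in S:r_j\le t<d_j\}|\bigr\}\,dt .\]
In this case one can find in polynomial time a schedule that meets them and in which the set of running jobs changes at most $3n^2$ times. For integral data they can also be met with preemptions at integral times only.
\end{lemma}

A schedule with integral preemptions can be \emph{compacted}: while some job waits in a slot with an idle machine, move its last unit to this slot. No completion time increases, and the result ends by time $T$.

\begin{lemma}\label{lem:discretize}
Given $\delta>0$, we can compute slotted instances with horizons at most $n^2\lceil p_{\max}/\delta\rceil$ such that $\alpha$-approximate slot schedules for them yield a schedule of cost at most $\alpha(\OPT+(n+2)\delta\, w(J))$.
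\end{lemma}
\begin{proof}
Round all sizes and release times up to multiples of $\delta$, and use $\delta$ as the time unit. Let $C_j$ be optimal completion times for the original instance, and let $d_j$ be $C_j+(n+1)\delta$ rounded up to a multiple of $\delta$. The new window of $j$ contains its old window shifted by $\delta$ and then extended by $n\delta$. Hence, the capacity of each non-empty set grows by at least $n\delta$, and its size by at most $n\delta$. So the deadlines $d_j\le C_j+(n+2)\delta$ can be met with integral preemptions. Measuring flow times from the original release times only adds a non-negative constant to the objective, which preserves approximation ratios.

Finally, cut the instance wherever two consecutive release times differ by at least the total size of all jobs, and shift each part to start at $0$. Compacted schedules for different parts do not interfere.
\end{proof}

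\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $N:=n^4/\eps$ and $J_i:=\{j:N^i\le p_j<N^{i+1}\}$ for $i\in\mathbb Z$. We guess a residue $a$ such that the sets $J_i\cup J_{i+1}$ with $i\equiv a\pmod{1/\eps}$ contribute at most $2\eps\OPT$ to an optimal schedule. For each such $i$, let $I_i$ be the instance with the jobs $J_i\cup\dots\cup J_{i+1/\eps}$ in which each job outside $J_i$ is \emph{enlarged} by $nN^i$.

Given schedules for the at most $2n$ non-empty instances $I_i$, let $d_j$ be the largest completion time of $j$ in any of them. These deadlines are feasible for the original instance. Indeed, for a non-empty set $S$ choose $i$ such that the largest job of $S$ is enlarged in $I_i$. Then $\capa(S)\ge p(S\cap I_i)+nN^i\ge p(S)$, where $p$ denotes original sizes.

Next, we bound $\OPT(I_i)$. Take an optimal schedule for $J$ with at most $3n^2$ changes. Place a grid with spacing $G:=N^{i+1}$ and a uniformly random offset on the time axis. Give $j\in I_i$ the deadline $C_j+2G$ if it is enlarged or runs at a grid point, and $C_j$ otherwise. The expected extension is at most $2p_j$ for $j\in J_i\cup J_{i+1}$ and at most $\eps p_j$ for all other jobs. Let $\gamma:=n^2N^i\le G$. With probability at least $1-3n^2\gamma/G>1/2$, the schedule does not change in $[\tau,\tau+\gamma]$ for any grid point $\tau$. Fix an offset with this property for which the weighted sum of the extensions is at most twice its expectation.

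We claim that these deadlines are feasible for $I_i$. Only sets $S$ with an enlarged job $k$ need to be checked. Let $\tau\ge C_k$ be the first grid point at which no job of $S$ runs. The interval $[\tau,\tau+\gamma)$ is not used by $S$. It lies in the new window of $k$, or in that of a job of $S$ running at $\tau-G$. Therefore $\capa(S)\ge p(S)+\gamma$, which covers all enlargements. By the choice of $a$ we conclude that $\sum_i\OPT(I_i)\le(1+O(\eps))\OPT$.

The sizes within $I_i$ differ by a factor of $(n/\eps)^{O(1/\eps)}$. Apply Lemma~\ref{lem:discretize} to $I_i$ with $\delta:=\eps p_{\min}/(n+2)$. This loses a factor of $1+\eps$ and gives polynomial horizons. In each slotted instance, scale the weights so that the largest is $T^2/\eps$, raise all weights to at least $1$, and round them up to powers of $1+\eps$. There are at most $T$ jobs, each with flow time in $[1,T]$, so this loses a factor of at most $(1+\eps)^2$.
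\end{proof}

\section{Algorithm for slotted instances}\label{sec:dp}

In this section we prove Lemma~\ref{lem:dp}. Fix an $\F$-structured schedule and its keys. We add two empty slots $-1$ and $T$.

\subsection{Clean slots}

A \emph{staircase at $t$} is a set of the form
\[\{j:r_j>t\}\ \cup\ \bigcup_{i=1}^{\ell}\bigl(\{j:r_j>t_i\}\setminus F_i\bigr),\]
where $0\le\ell\le m$, the $t_i$ are slots, and $F_i\in\F$. There are $(T|\F|)^{O(m)}$ staircases, and they do not depend on the schedule.

\begin{defn}
Let $x\in\mathbb N\cup\{\infty\}$. Slot $t$ is \emph{$x$-clean} if
\begin{enumerate}
\item[(C1)] no started job waits in $t$ with a key smaller than $x$, and
\item[(C2)] there is a staircase $S_t$ at $t$ such that each job $j\notin R_t$ with $\kappa_j<x$ lies in $S_t$ if and only if it is not started in $t$.
\end{enumerate}
\end{defn}

An $x$-clean slot is $y$-clean for all $y\le x$. Every slot is $1$-clean, and the slots $-1$ and $T$ are $\infty$-clean. If no job with a key smaller than $x$ waits in $t$, then $t$ is $x$-clean with $\ell=0$. A job that waits in a slot is alive in the next one with the same key. Hence, by (S2), the slot $s_x-1$ is $(x+1)$-clean for every key value $x$.

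\begin{lemma}\label{lem:clean}
For every slot $t\in\{0,\dots,T-1\}$ and every $x$ there is an $x$-clean slot $t^*\ge t$ such that each job that runs in one of the slots $t,\dots,t^*$ with a key of at least $x$ belongs to $R_{t^*}$.
\end{lemma}
\begin{proof}
Set $t_1:=t$ and $x_1:=x$. If no job with a key smaller than $x_i$ waits in $t_i$, we stop. Otherwise, let $j_i$ be the one with the largest such key. Let $x_{i+1}$ be this key, and let $t_{i+1}$ be the next slot in which $j_i$ runs.

In slot $t_{i+1}$, job $j_i$ runs with key $x_{i+1}$ while $j_{i+1}$, if it exists, waits with a smaller key. By (S1), $j_i$ afterwards runs whenever $j_{i+1}$ does. It follows that $j_1,\dots,j_i$ all run in $t_{i+1}$. Since $j_{i+1}$ waits there, the chosen jobs are distinct. So the process stops at a slot $t^*:=t_{\ell+1}$ with $\ell\le m$ and $j_1,\dots,j_\ell\in R_{t^*}$.

Each $j_h$ waits throughout $[t_h,t_{h+1})$ with key $x_{h+1}$, and the values $x_h$ decrease. Thus (S1) gives, for each $i\le\ell$:
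\begin{equation}\label{eq:shadow}
\text{a job that runs in a slot of $[t_i,t^*)$ with a key larger than $x_{i+1}$ belongs to $R_{t^*}$.}
\end{equation}
For $i=1$ this is the assertion about keys of at least $x$, which is trivial if $\ell=0$. To see that $t^*$ is $x$-clean, let
\[S:=\{j:r_j>t^*\}\cup\bigcup_{i=1}^\ell\{j:r_j>t_i,\ \kappa_j>x_{i+1}\}.\]
This is a staircase with $F_i=L_{x_{i+1}}$, because $s_{x_{i+1}}\le r_{j_i}\le t_i$. By \eqref{eq:shadow}, no job of $S\setminus R_{t^*}$ is started in $t^*$.

Conversely, let $j$ wait in $t^*$ with a key $y<x$. Since the process stopped, $y\ge x_{\ell+1}$. The values $x_2,\dots,x_{\ell+1}$ belong to other jobs, so $x_{i+1}<y<x_i$ for some $i$. By \eqref{eq:shadow}, $j$ did not run in $[t_i,t^*)$. If $r_j\le t_i$, then $j$ waited in $t_i$ with key $y$, contrary to the choice of $j_i$. Hence $r_j>t_i$. So $j$ is not started, $\kappa_j=y$, and $j\in S$. This proves (C1) and (C2).
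\end{proof}

\subsection{Recursive decomposition}

Let $(a,b)$ denote the set of slots strictly between $a$ and $b$, and set $s_\infty:=0$ and $L_\infty:=J$. Let $x$ be a key value or $\infty$. We call $(a,b)$ \emph{good for $x$} if $a$ and $b$ are $x$-clean, $s_x\le a+1$, and at most $m$ jobs run in $(a,b)$ with a key larger than $x$. The interval $(-1,T)$ is good for $\infty$.

\begin{lemma}\label{lem:split}
Each non-empty good interval $(a,b)$ contains a slot $c$ such that $(a,c)$ and $(c,b)$ are good.
\end{lemma}
\begin{proof}
Let $(a,b)$ be good for $x$. If it contains an $x$-clean slot, we split there, and both parts are good for $x$. Otherwise, let $y<x$ be the largest integer such that some $c\in(a,b)$ is $y$-clean. Since $c$ is not $(y+1)$-clean, $y$ must be a key of a job released at or before $c$. In particular, $s_y\le c$.

No slot of $(a,b)$ is $(y+1)$-clean, but $s_y-1$ is. Hence $s_y\le a+1$. For the same reason, Lemma~\ref{lem:clean} applied to $a+1$ and $y+1$ returns a slot $t^*\ge b$. So at most $m$ jobs run in $(a,b)$ with a key larger than $y$, and both parts are good for $y$.
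\end{proof}

\begin{lemma}\label{lem:content}
Let $(a,b)$ be good for $x$. There is a set $E$ of at most $3m+1$ jobs such that each $j\notin E$ is processed entirely in $(a,b)$ if $j\in(S_a\setminus S_b)\cap L_x$, and does not run in $(a,b)$ otherwise.
\end{lemma}
\begin{proof}
Let $E$ consist of $R_a$, $R_b$, the jobs that run in $(a,b)$ with a key larger than $x$, and the job that uses the value $x$, if any.

Suppose that $j\notin E$ runs in $(a,b)$. In its first slot there, its key is smaller than $x$. If $j$ were started in $a$, it would wait in $a$ with this key, contrary to (C1). So $j$ is not started in $a$, $\kappa_j<x$, and $j\in S_a$. It is started in $b$, so $j\notin S_b$, and by (C1) it is complete before $b$. Finally, (S2) and $s_x\le a+1$ give $r_j\ge s_x$, so $j\in L_x$.

Conversely, a job $j\notin E$ in $(S_a\setminus S_b)\cap L_x$ has $\kappa_j<x$. By (C2) it is started in $b$ but not in $a$, so it runs in $(a,b)$.
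\end{proof}

\subsection{Algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
A \emph{cell} $(I,v,Z)$ consists of an interval $I$ of slots, integers $0\le v_j\le p_j$, and a set $Z\subseteq\{j:v_j>0\}$. A solution for the cell gives each job $j$ exactly $v_j$ slots of $I$, respecting the release times and the $m$ machines. Its cost is $\sum_{j\in Z}w_j(e_j-r_j)$, where $e_j$ is the end of the last slot of $j$ in $I$.

We keep a cell only if there is a set $Y=(S\setminus S')\cap F$, with staircases $S,S'$ and $F\in\F$, such that all but $3m+1$ jobs satisfy the following: $v_j=p_j$ and $j\in Z$ if $j\in Y$, and $v_j=0$ otherwise. There are $(T|\F|)^{O(m)}$ such cells.

Cells with $|I|\le1$ are solved directly or declared infeasible. For a longer cell we try all triples of cells whose intervals split $I$ into a left part, a single slot, and a right part. We require that their vectors sum to $v$, that their sets partition $Z$, and that a job in the set of one part has no slots in the parts to its right. Then solutions for the parts combine to a solution for the cell, and their costs add. We store the cheapest combination and output the solution for $(\{0,\dots,T-1\},p,J)$, which is a slot schedule of the stored cost.

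By Lemmas~\ref{lem:split} and~\ref{lem:content}, every $\F$-structured schedule can be assembled in this way, where $Z$ is the set of jobs that complete in $I$. Hence, the output costs no more than any such schedule.
\end{proof}

\section{Definition of a structured near-optimal solution}\label{sec:structure}

In this section we prove Lemma~\ref{lem:structure}. All \emph{times} are integers in $[0,T]$. Job $j$ is \emph{pending} at time $t$ if $r_j<t<C_j$. Thus, the cost of a slot schedule is $w(J)$ plus the sum of the pending weight over all times. Job $j$ is \emph{inside} $[s,e]$ if $s\le r_j$ and $C_j\le e$.

To \emph{reschedule} a set $Q$ means to change the slots of its jobs while keeping the number of jobs of $Q$ in every slot. This preserves the \emph{backlog} of $Q$ at each time $t$, i.e., the remaining work of its jobs released before~$t$.

\subsection{Two exchange lemmas}

\begin{lemma}\label{lem:fifo}
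A set $Q$ of jobs of size at most $b$ can be rescheduled such that, whenever $j\in Q$ has $C_j>t$, the later jobs of $Q$ receive at most $2mb$ units of processing before time $t$. In particular, if $j$ is pending at $t$, then $j$ and the later jobs of $Q$ released before $t$ have total size at most $3mb$ plus the backlog of $Q$ at $t$.
\end{lemma}
\begin{proof}
Reschedule $Q$ so as to maximize $\sum_\tau\sum_{j\in R_\tau\cap Q}j\cdot\tau$. Let $j$ run in a slot $\tau\ge t$, and consider the units of later jobs before $t$. At most $mb$ of them lie in slots used by $j$, and at most $mb$ belong to jobs in $R_\tau$. Suppose that there is another unit, of job $k$ in slot $\tau'$. As $\tau'\ge r_k\ge r_j$, we can give $\tau'$ to $j$ and $\tau$ to $k$. This increases the sum by $(k-j)(\tau-\tau')>0$, a contradiction.
\end{proof}

The additive term $3mb$ is too expensive if only few jobs of $Q$ are pending. For jobs of similar sizes, the next lemma avoids it.

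\begin{lemma}\label{lem:tokens}
There is an integer $\Gamma=\Gamma(m,\eps)$ with the following property. Let $Q$ be a set of jobs with sizes in $[b,(1+\eps)b]$, of which $\nu(t)$ are pending at time $t$. Then $Q$ can be rescheduled such that at each time $t$ at most $(2+O(\eps))\nu(t)$ of its jobs are pending, and these are among the last $\Gamma\nu(t)$ jobs of $Q$ released before $t$.
\end{lemma}
\begin{proof}
We ignore all other jobs and number the jobs of $Q$ consecutively. Let $M:=m/\eps$, and call $t$ \emph{quiet} if $\nu(t)\le M$. For any two consecutive quiet times $s<e$, apply Lemma~\ref{lem:fifo} to the jobs inside $[s,e]$. We call the result the \emph{reference schedule}. Below, completion times and the slots of a job refer to it. Let $\nu'(t)$ be its number of pending jobs. At quiet times $\nu'(t)=\nu(t)$, and at all other times $\nu'(t)\le(1+\eps)(\nu(t)+3m)\le(1+O(\eps))\nu(t)$.

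\paragraph{Late and punctual jobs.}
Say that $k$ \emph{overtakes} $j$ if $k>j$ and $C_k<C_j$. A job is \emph{late} if more than $2M$ jobs overtake it, and \emph{punctual} otherwise. By definition,
\begin{equation}\label{eq:punctual}
\text{if $k$ is punctual and $C_k>t$, then at most $2M+\nu'(t)$ later jobs are released before $t$.}
\end{equation}
A job inside one of the intervals $[s,e]$ can be overtaken only by jobs inside the same interval, so by at most $2m(1+\eps)\le 2M$ jobs. Hence, each late job is pending at a quiet time. A late job that is alive in a given slot is therefore pending at the nearest quiet time to the left or to the right. So at most $2M$ late jobs are alive in any slot.

Among any $2M+1$ consecutive jobs, one is punctual. Otherwise, one of them completes by the release time of the last one. This job can be overtaken only within the group, so it is not late.

Color the late jobs with $2M$ colors such that jobs of one color have disjoint windows $[r_j,C_j)$. Split the slots of each late job $j$ into two \emph{tokens} of at most $\lceil p_j/2\rceil$ slots each. Distinguishing first and second tokens, we get $4M$ token colors. We distribute the punctual jobs cyclically over these colors. Then any $4M(2M+1)$ consecutive jobs contain a punctual job of each color.

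\paragraph{Chains.}
For each token of a late job $j$ we build a chain $j=k_0<k_1<\dots<k_\ell$. Given $k_i$, let $Z_i$ consist of the slots of $j$ and of $k_i$. For the second token, we also add to $Z_0$ the slots of the job $k_1$ of the first token's chain, if it exists. In all cases $|Z_i|\le3b$. The \emph{successor} of $k_i$ is the first punctual job after $k_i$ that
\begin{itemize}
\item has the color of the token,
\item has at least $\lceil p_j/2\rceil$ slots outside $Z_i$, and
\item does not overtake $k_i$, in case $i\ge1$.
\end{itemize}
If the successor exists and completes before $C_j$, it becomes $k_{i+1}$. Otherwise, the chain ends.

A job that violates the second condition has at least $b-\lceil p_j/2\rceil+1\ge b/3$ slots in $Z_i$, so there are at most $9m$ such jobs. At most $2M$ jobs violate the third condition. Let $\Gamma_0:=(9m+2M+1)\cdot4M(2M+1)$. Then either the successor is among the next $\Gamma_0$ jobs, or at most $\Gamma_0$ jobs follow $k_i$. The windows of $k_1,\dots,k_\ell$ lie in the window of $j$. By the coloring, each punctual job therefore belongs to at most one chain.

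\paragraph{Rescheduling.}
Let $h_0:=r_j$, $h_i:=C_{k_i}$ for $1\le i\le\ell$, and $h_{\ell+1}:=C_j$. This sequence is non-decreasing. Let $a_i$ be the number of slots of the token from time $h_i$ on. We give $k_i$ the $a_i-a_{i+1}$ slots of the token in $[h_i,h_{i+1})$. If $i<\ell$, it also takes from $k_{i+1}$ exactly $a_{i+1}$ slots outside $Z_i$.

Each $k_i$ thus gives up $a_i$ slots and receives $a_i$ slots, none before its release time. No job gets a slot twice, by the definition of the sets $Z_i$ and because for $i\ge1$ the token slots of $k_i$ come after $C_{k_i}$. So we have rescheduled $Q$.

The slots that $k_i$ receives end by $h_{i+1}$. Consider a job that is now pending at $t$. Either it is punctual and was pending in the reference schedule, or it is the job $k_i$ of some chain with $h_i\le t<h_{i+1}$. In the latter case, the late job of this chain was pending at $t$. Each late job has two chains, so at most $2\nu'(t)$ jobs are pending. Also, in the latter case the successor of $k_i$, if it exists, completes after $t$. By \eqref{eq:punctual}, each pending job is thus followed by at most $\Gamma_0+2M+\nu'(t)$ jobs released before $t$. Since $\nu(t)\ge1$ if any job is pending, the lemma follows.
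\end{proof}

\subsection{Levels and stages}

Fix an optimal slot schedule, and let $W(t)$ be its pending weight at time $t$. Let $K:=(1/\eps)^{1/\eps}$. For an offset $a\in\{1,\dots,1/\eps\}$ define thresholds $\theta_\lambda:=\eps^{-a}K^{\lambda-1}$ for $\lambda\in\mathbb Z$. The \emph{level} $\lambda(t)$ is the smallest $\lambda\ge0$ with $W(t)<\theta_\lambda$. Since $\theta_0\le1$, we have $\lambda(t)=0$ exactly if $W(t)=0$. If $W(t)>0$, then $\theta_{\lambda(t)-1}\le W(t)$, and $\theta_{\lambda(t)-1}\le\eps W(t)$ for all offsets but one. We fix an offset with
\begin{equation}\label{eq:offset}
\sum_{t:\lambda(t)\ge1}\theta_{\lambda(t)-1}\le2\eps\sum_tW(t).
\end{equation}
A \emph{$\mu$-checkpoint} is a time of level at most $\mu$. The times $0$ and $T$ are checkpoints for all $\mu\ge0$. For $\mu\ge1$, a \emph{$\mu$-interval} is an interval $[s,e]$ between two consecutive $(\mu-1)$-checkpoints.

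Job $j$ has \emph{density class} $c$ if $(1+\eps)^c\le p_j/w_j<(1+\eps)^{c+1}$. A \emph{type} consists of all jobs with the same weight and the same density class. Let $\nu_\sigma(t)$ be the number of jobs of type $\sigma$ that are pending at $t$ in the optimal schedule. Let $D$ be the number of non-empty density classes times $2+\lceil\log_{1+\eps}K\rceil$, so $D=O_\eps(\log T)$. We define
\[u_\mu:=\frac{\theta_{\mu-1}}{6mD},\qquad Q_{c,\mu}:=\{j:\ j\text{ has density class }c\text{ and }w_j\le u_\mu\}.\]
Let $W_\mu(t)$ be the part of $W(t)$ due to jobs of weight at most $u_\mu$.

We modify the optimal schedule in stages. In stage $0$ we apply Lemma~\ref{lem:tokens} to each type. In stage $\mu=1,2,\dots,\max_t\lambda(t)$ we apply Lemma~\ref{lem:fifo}, for each $c$ and each $\mu$-interval, to the jobs of $Q_{c,\mu}$ that are currently inside this interval. A \emph{stage-$\mu$ job} is a job for which $\mu$ is the last stage in which it took part. From now on, ``pending'' and $C_j$ refer to the final schedule. Backlogs are preserved, so no job is pending at a time of level $0$.

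We regard the types and the sets $Q_{c,\mu}$ with $\mu\ge1$ as \emph{sequences}, ordered by job index. \emph{Tier $\mu$} consists of the sequences $Q_{c,\mu}$ and the types with weight in $(u_\mu,u_{\mu+1}]$. Each tier has at most $D$ sequences. Since $u_1<1$, each type lies in a tier $\mu\ge1$. The \emph{home} of a stage-$0$ job is its type, and the home of a stage-$\mu$ job with $\mu\ge1$ is the sequence $Q_{c,\mu}$ that contains it.

A job with home in tier $\mu<\max_t\lambda(t)$ has weight at most $u_{\mu+1}$, but did not take part in stage $\mu+1$. So it is not inside a $(\mu+1)$-interval. In other words,
\begin{equation}\label{eq:home}
\text{each job with home in tier $\mu<\textstyle\max_t\lambda(t)$ is pending at some $\mu$-checkpoint.}
\end{equation}
For a sequence $\sigma$, let $\ell_\sigma(t)$ be the weight of the shortest suffix of $\{j\in\sigma:r_j<t\}$ that contains all jobs with home $\sigma$ that are pending at $t$.

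\begin{lemma}\label{lem:stages}
Let $t$ be a time and $\lambda:=\lambda(t)$.
\begin{enumerate}
\item[(a)] If $\lambda\ge1$, the pending jobs other than stage-$\lambda$ jobs weigh at most $(2+O(\eps))(W(t)-W_\lambda(t))+O(\theta_{\lambda-1})$.
\item[(b)] For each $\mu\ge1$ we have $\sum_c\ell_{Q_{c,\mu}}(t)\le(1+\eps)W_\mu(t)+O(\theta_{\mu-1})$.
\item[(c)] The sum of $\ell_\sigma(t)$ over all types $\sigma$ is at most $\Gamma\, W(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (c) follows from Lemma~\ref{lem:tokens}, since stage-$0$ jobs are not moved again.

Let $\mu\ge1$. A stage-$\mu$ job can be pending at $t$ only if $t$ is in the interior of a $\mu$-interval $[s,e]$, and in particular only if $\mu\le\lambda$. For each class $c$ with such a job, consider the earliest one. Let $P_c$ consist of this job and all later jobs released before $t$ that took part in the same application of Lemma~\ref{lem:fifo}.

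Every set that was rescheduled up to this application is contained in $Q_{c,\mu}$ or disjoint from it. So the backlog of $Q_{c,\mu}$ at $t$ was still the one of the optimal schedule. It is at most $(1+\eps)^{c+1}$ times the contribution of class $c$ to $W_\mu(t)$. We use Lemma~\ref{lem:fifo} with $b=(1+\eps)^{c+1}u_\mu$, divide by $(1+\eps)^c$, and sum over $c$. This gives
\begin{equation}\label{eq:participants}
\sum_cw(P_c)\le(1+\eps)\bigl(W_\mu(t)+3mDu_\mu\bigr)\le(1+\eps)W_\mu(t)+\theta_{\mu-1}.
\end{equation}
In particular, at any $\mu$-checkpoint the pending stage-$\mu$ jobs weigh at most $3\theta_\mu$.

For (a), we distinguish three kinds of pending jobs. By \eqref{eq:home}, a stage-$\mu$ job with $1\le\mu<\lambda$ is also pending at the nearest $\mu$-checkpoint to the left or right of $t$. These jobs weigh at most $\sum_{1\le\mu<\lambda}6\theta_\mu=O(\theta_{\lambda-1})$. A stage-$0$ job of weight at most $u_\lambda$ did not take part in stage $\lambda$, so it is pending at the nearest $(\lambda-1)$-checkpoint to the left or right. By Lemma~\ref{lem:tokens}, these jobs weigh $O(\theta_{\lambda-1})$. By the same lemma, the heavier stage-$0$ jobs weigh at most $(2+O(\eps))(W(t)-W_\lambda(t))$.

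Part (a) and \eqref{eq:participants} show that the total pending weight at any time $t'$ is $O(\theta_{\lambda(t')})$. For (b), consider a job that lies in the suffix defining $\ell_{Q_{c,\mu}}(t)$ but not in $P_c$. It is released in $[s,t)$ and was not inside $[s,e]$ in stage $\mu$, so it was pending at $e$. Then it took part in no further stage, and it is pending at $e$ in the final schedule. Since $\lambda(e)\le\mu-1$, all these jobs together weigh $O(\theta_{\mu-1})$. Adding \eqref{eq:participants} proves (b).
\end{proof}

\subsection{Rounding the sets of pending jobs}

At time $t$ we describe only the jobs that have not seen a lower level since their release:
\[J(t):=\{j:\ r_j<t\text{ and }\lambda(t')\ge\lambda(t)\text{ for all }t'\in(r_j,t]\}=\{j:s(t)\le r_j<t\}.\]
Here $s(t)$ is the last time before $t$ with a lower level, and $s(t):=0$ if $\lambda(t)=0$.

\begin{lemma}\label{lem:sets}
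There are sets $A(t)\subseteq J(t)$, empty if $\lambda(t)=0$, with the following properties.
\begin{enumerate}
\item[(A1)] $A(t)$ contains each job of $J(t)$ that is pending at $t$.
\item[(A2)] If $t<t'$ and $j\in J(t)\cap A(t')$, then $j\in A(t)$.
\item[(A3)] $w(A(t))\le(2+O(\eps))W(t)+O(\theta_{\lambda(t)-1})$.
\item[(A4)] All sets $J(t)\setminus A(t)$ belong to a family that can be computed from the instance in time $T^{O_{m,\eps}(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma$ be a sequence of tier $\mu$. Let $\pos_\sigma(j)$ be the weight of the jobs before $j$ in $\sigma$, and let $\omega_\sigma(t)$ be the weight of the jobs of $\sigma$ released before $t$. Let $t^\mu$ be the first $\mu$-checkpoint at or after $t$, and define
\[\pi_\sigma(t):=\min\bigl(\{\omega_\sigma(t)\}\cup\{\pos_\sigma(j):j\text{ has home }\sigma,\ C_j>t^\mu\}\bigr).\]
Both $\omega_\sigma$ and $\pi_\sigma$ are non-decreasing in $t$, and $0\le\omega_\sigma(t)-\pi_\sigma(t)\le\ell_\sigma(t^\mu)$.

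Let $g$ be the smallest integer with $K^{g-1}\ge\Gamma$, and write $\lambda:=\lambda(t)$. At time $t$, we call the sequences $Q_{c,\mu}$ with $\mu\le\lambda$ and the types of tiers $\mu\le\lambda-g$ \emph{coarse}. For a coarse sequence $\sigma$ of tier $\mu$ we set
\[\beta:=2^{\lambda-\mu}u_\mu,\qquad\hat\pi_\sigma(t):=\beta\left\lfloor\frac{\min\{\pi_\sigma(t),\ \omega_\sigma(t)-\beta\}}{\beta}\right\rfloor .\]
Let $A(t)$ consist of all $j\in J(t)$ that are pending at $t$ or satisfy $\pos_\sigma(j)\ge\hat\pi_\sigma(t)$ for some coarse $\sigma\ni j$. Then (A1) holds, and $A(t)=\emptyset$ at level $0$.

\paragraph{Property (A2).}
Since $j\in J(t')$ and $r_j<t$, we have $\lambda(t)\ge\lambda(t')$. If $j$ is pending at $t'$, it is pending at $t$. A sequence that is coarse at $t'$ is also coarse at $t$, and its value $\beta$ at $t$ is an integral multiple of the one at $t'$. By monotonicity of $\omega_\sigma$ and $\pi_\sigma$, we get $\hat\pi_\sigma(t)\le\hat\pi_\sigma(t')$.

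\paragraph{Property (A3).}
Let $j\in J(t)$ be pending at $t$ and have a coarse home $\sigma$ of tier $\mu$. Then $C_j>t^\mu$. For $\mu=\lambda$ this holds because $t^\mu=t$. For $\mu<\lambda$ it follows from \eqref{eq:home}, since $(r_j,t]$ contains no $\mu$-checkpoint. Hence $\pos_\sigma(j)\ge\hat\pi_\sigma(t)$. So the suffixes of the coarse sequences contain all pending jobs of $J(t)$ with a coarse home, including those of stage $\lambda$.

The suffix of $\sigma$ weighs at most $\omega_\sigma(t)-\hat\pi_\sigma(t)\le\ell_\sigma(t^\mu)+2\beta$. We sum the first terms using Lemma~\ref{lem:stages}(b) and (c). The sequences $Q_{c,\lambda}$ contribute $(1+\eps)W_\lambda(t)+O(\theta_{\lambda-1})$. The sequences $Q_{c,\mu}$ with $\mu<\lambda$ contribute $\sum_{\mu<\lambda}O(\theta_\mu)=O(\theta_{\lambda-1})$. The coarse types contribute at most $\Gamma\sum_{\mu\le\lambda-g}\theta_\mu\le2\theta_{\lambda-1}$. The terms $2\beta$ sum to at most $2Du_\lambda\sum_{i\ge0}(2/K)^i\le\theta_{\lambda-1}$. Adding Lemma~\ref{lem:stages}(a) proves (A3).

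\paragraph{Property (A4).}
We use the following count. Consider non-negative integer vectors whose coordinates come in groups $i=1,2,\dots$ of at most $D$ coordinates each. Suppose that the sum of all entries, with group $i$ counted $i$ times, is at most $B$. Evaluating the generating function at $1/2$ shows that the number of such vectors is at most
\begin{equation}\label{eq:count}
2^B\prod_{i\ge1}(1-2^{-i})^{-D}\le2^B4^D.
\end{equation}
We enumerate the offset $a$ and the values $t$, $s(t)$, and $\lambda$. They determine $J(t)$, the coarse sequences, and their values $\beta$ and $\omega_\sigma(t)$. Then $\hat\pi_\sigma(t)$ is determined by the non-negative integer
\[z_\sigma:=\left\lfloor\frac{\omega_\sigma(t)-\beta}{\beta}\right\rfloor-\frac{\hat\pi_\sigma(t)}{\beta}\ \le\ \frac{\omega_\sigma(t)-\pi_\sigma(t)}{\beta}\ \le\ \frac{\ell_\sigma(t^\mu)}{\beta}.\]
By Lemma~\ref{lem:stages}, the numbers $z_\sigma$ of tier $\mu$ sum to $O(\Gamma\theta_\mu)/(2^{\lambda-\mu}u_\mu)=O_{m,\eps}(D)\cdot2^{-(\lambda-\mu)}$. We put tier $\mu$ into group $\lambda-\mu+1$. Then \eqref{eq:count} leaves $2^{O_{m,\eps}(D)}$ possibilities for the vector $(z_\sigma)$.

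All other jobs of $A(t)$ are pending stage-$0$ jobs whose types lie in tiers $\lambda-g+i$ with $i\ge1$. A job of such a type weighs at least $i\cdot u_{\lambda-g+1}$, and $W(t)/u_{\lambda-g+1}\le 6mDK^g$. By \eqref{eq:count}, there are $2^{O_{m,\eps}(D)}$ possibilities for the numbers $\nu_\sigma(t)$ of these types, and their sum is $O_{m,\eps}(D)$. Given these numbers, Lemma~\ref{lem:tokens} confines the jobs in question to a known set of at most $\Gamma\sum_\sigma\nu_\sigma(t)=O_{m,\eps}(D)$ jobs. We try all its subsets. Since $D=O_\eps(\log T)$, this proves (A4).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:structure}}

Define the deadline $d_j:=\min\{t:j\in J(t)\setminus A(t)\}$. It exists because $T$ has level $0$. By (A1) the final schedule meets these deadlines. By (A2),
\begin{equation}\label{eq:deadline}
\text{for }j\in J(t)\text{ we have }d_j>t\text{ if and only if }j\in A(t).
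\end{equation}

\paragraph{Cost.}
Let $r_j<t<d_j$, and let $t'\le t$ be the last time with $j\in J(t')$. It exists since $j\in J(r_j+1)$. Then $j\in A(t')$, and all times in $(t',t]$ have a higher level than $t'$. So either $t'=t$, or $t'$ is the last $\mu$-checkpoint before $t$ for $\mu=\lambda(t')\in[1,\lambda(t))$. In the second case $w(A(t'))=O(\theta_\mu)$ by (A3). Hence, the jobs with $r_j<t<d_j$ weigh at most $w(A(t))+O(\theta_{\lambda(t)-1})$, and there are none if $\lambda(t)=0$. With (A3) and \eqref{eq:offset} we obtain
\[\sum_jw_j(d_j-r_j)\le w(J)+(2+O(\eps))\sum_tW(t).\]
The optimal cost is $w(J)+\sum_tW(t)$. So it remains to find a structured schedule that meets the deadlines.

\paragraph{Property (S1).}
Sort the jobs by deadline, and among equal deadlines put later jobs first. The key of a job is its rank in this order, in all slots. Among the slot schedules that meet the deadlines, choose one for which the sequence $(\sum_{j\in R_t}\kappa_j)_{t=0,1,\dots}$ is lexicographically smallest. Suppose that $j$ waits in $t$, that $k\in R_t$ has a larger key, and that $j$ runs without $k$ in a slot $t'>t$. Since $t'<d_j\le d_k$, we can give $t$ to $j$ and $t'$ to $k$. This makes the sequence smaller, a contradiction.

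\paragraph{Property (S2).}
Let $x$ be the key of job $k$. A job $j\ge k$ has a key of at most $x$ if and only if $d_j\le d_k$. Since $k\in J(d_k)$, every $j\ge k$ released before $d_k$ lies in $J(d_k)$. By \eqref{eq:deadline}, the condition is therefore equivalent to $j\in J(d_k)\setminus A(d_k)$. A job $j<k$ has a key of at most $x$ if and only if $d_j<d_k$.

If $d_k=r_k+1$, set $s_x:=r_k$. Every $j<k$ with $d_j<d_k$ is complete by time $s_x$. So the first part of (S2) holds, and $L_x$ contains no job $j<k$.

Otherwise, let $t^-$ be the last time before $d_k$ with $k\in J(t^-)$, and set $s_x:=s(t^-)\le r_k$. Since $k\in A(t^-)$, we have $\lambda(t^-)\ge1$ and hence $\lambda(s_x)<\lambda(t^-)$. The times in $(s_x,t^-]$ have level at least $\lambda(t^-)$, and those in $(t^-,d_k)$ have a level larger than $\lambda(t^-)$. Recall that $j\in J(d_j)$ for every job $j$. So a job released before $s_x$ cannot have its deadline in $(s_x,d_k)$, which is the first part of (S2). A job $j<k$ with $r_j\ge s_x$ lies in $J(t^-)$ and cannot have its deadline in $(t^-,d_k)$. By \eqref{eq:deadline},
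\[L_x=\{j\ge k:\ j\in J(d_k)\setminus A(d_k)\}\ \cup\ \{j<k:\ j\in J(t^-)\setminus A(t^-)\}.\]

Let $\F$ consist of $J$ and all sets $\{j\in B:j\ge k\}\cup\{j\in B':j<k\}$, where $k\in J$ and each of $B,B'$ is empty or belongs to the family from (A4). Then our schedule is $\F$-structured. This completes the proofs of Lemma~\ref{lem:structure} and Theorem~\ref{thm:main}.\qed

\section{Total flow time}\label{sec:total}

We now assume unit weights and let $m$ be arbitrary. Theorem~\ref{thm:total} follows from two lemmas, for few and for many machines.

\begin{lemma}\label{lem:few}
For a slotted instance with unit weights, a best slot schedule can be found in time $T^{O(m)}$.
\end{lemma}

\begin{lemma}\label{lem:many}
For a slotted instance with unit weights, the best slot schedule can be approximated within a factor of $1+O\bigl(\eps+\log^5T/(\eps^2m)\bigr)$ in time polynomial in $T$ and $1/\eps$.
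\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Apply Lemma~\ref{lem:discretize} with $\delta:=\eps p_{\max}/(n(n+2))$. Since $\OPT\ge p_{\max}$, we lose a factor of $1+\eps$, and $T=O(n^4/\eps)$. Use Lemma~\ref{lem:many} if $m\ge\log^5(n/\eps)/\eps^3$, and Lemma~\ref{lem:few} otherwise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $q_j(t)$ be the remaining size of $j$ at the start of slot $t$, and use the keys $\kappa_j(t):=nq_j(t)+j$. Then (S2) holds with $s_x=0$ if $\F$ consists of the $n+1$ prefixes of the jobs sorted by $np_j+j$. Among the best slot schedules, choose one that lexicographically minimizes $(\sum_{j\in R_t}\kappa_j(t))_t$.

Suppose that $j$, $k$, and $t$ violate (S1), so $q_j(t)\le q_k(t)$. From $t$ on, keep the slots in which both jobs run. Of the slots in which exactly one of them runs, give $j$ the first ones, as many as it had before, and give $k$ the rest. As (S1) is violated, $j$ had at least one, so it now replaces $k$ in slot $t$. Job $k$ had at least as many of these slots as $j$. Hence, $j$ now completes by $\min\{C_j,C_k\}$, and $k$ by $\max\{C_j,C_k\}$. This contradicts our choice. So the schedule is $\F$-structured, and Lemma~\ref{lem:dp} applies.
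\end{proof}

\subsection{A queue with few overdue tasks}

For Lemma~\ref{lem:many} we need the following subroutine. For a function $\varphi$ on the slots and an interval $I$, we write $\varphi(I):=\sum_{t\in I}\varphi(t)$.

\begin{lemma}\label{lem:queue}
Consider tasks with sizes in $[b,2b)$, integral release times $r_j$, and integral due dates $e_j>r_j$. Let slot $t$ have a capacity $\varphi(t)\in[0,M]$, where $M\ge1$. Suppose that there are $H_t\ge0$ such that for all $s<t\le T$, the tasks with $r_j\ge s$ and $e_j\le t$ have total size at most $\varphi([s,t))+bH_t$. Then we can assign the capacity fractionally, at most one unit per task and slot, such that at each time $t\le T$ at most $H_t+O(M)$ tasks with $e_j\le t$ are unfinished.
\end{lemma}
\begin{proof}
In each slot, go first through the started unfinished tasks, and then through the other released unfinished tasks by due date. Give each task the minimum of $1$, its remaining size, and the remaining capacity. When a task is started, each task before it in the list has received a full unit or has finished. So at most $M+1$ tasks are started and unfinished at the end of any slot.

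Fix $t$. Let $s\in[0,t]$ be minimal such that in each slot of $[s,t)$ the capacity is exhausted and no task with due date after $t$ is started. By minimality, each task with $r_j<s$ and $e_j\le t$ was started before $s$. Thus, apart from at most $2b(M+1)$ units, the capacity of $[s,t)$ goes to tasks with $r_j\ge s$ and $e_j\le t$. Their remaining size at $t$ is at most $bH_t+2b(M+1)$, so at most $H_t+2(M+1)$ of them are not started.
\end{proof}

\subsection{Algorithm}

We solve the following linear program, whose variables range over $r_j\le t<d\le T$:
\begin{align*}
\min\ \sum_{j,d}(d-r_j)x_{j,d}\quad\text{s.t.}\quad&\sum_dx_{j,d}=1\quad\forall j,&&\sum_ty_{j,d,t}=p_jx_{j,d}\quad\forall j,d,\\
&\sum_{j,d}y_{j,d,t}\le m\quad\forall t,&&0\le y_{j,d,t}\le x_{j,d}\quad\forall j,d,t.
\end{align*}
Its value $\mathrm{LP}$ is at most the cost of the best slot schedule. If $x_{j,d}>0$, the vector $(y_{j,d,t}/x_{j,d})_t$ has entries in $[0,1]$ and sum $p_j$. So we can write it as a convex combination of polynomially many sets of $p_j$ slots. This defines for each job a random set $B_j$ of $p_j$ slots, none before $r_j$. With $e_j:=1+\max B_j$, define
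\[\bar N(t):=\sum_j\Pr[t\in B_j],\qquad\bar X(t):=\sum_j\Pr[r_j\le t<e_j].\]
Then $\bar N(t)\le\min\{m,\bar X(t)\}$, $\sum_t\bar N(t)=p(J)$, and $\sum_t\bar X(t)\le\mathrm{LP}$.

Let $L:=\lceil\log_2T\rceil+1$, $\eta:=\eps/L$, $H:=c_0L/\eta$ for a large constant $c_0$, and $\Lambda:=2H/\eta$. We draw all sets $B_j$ and \emph{mark} each job with probability $\eta$, all independently.

We treat each of the at most $L$ size classes $[b,2b)$, where $b$ is a power of $2$, separately. Fix a class, and let $N(t)$ and $X(t)$ be its contributions to $\bar N(t)$ and $\bar X(t)$. The class will use at most $N(t)$ units in slot $t$. Call $t$ \emph{wide} if $N(t)\ge\Lambda$, and \emph{narrow} otherwise. Let $U(t)$ be the number of unmarked jobs with $t\in B_j$.

Job $j$ is in \emph{group $h$} if the number of narrow slots in $B_j$ lies in $[2^h,2^{h+1})$. Here $1\le 2^h\le b$. For narrow $t$, let $N_h(t)$ be the expected number of jobs in group $h$ with $t\in B_j$, and let $U_h(t)$ be the actual number of unmarked such jobs. For wide $t$ both are $0$.

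Consider a sum of independent variables in $[0,\beta]$ with mean $\mu$. By the Chernoff bound, it deviates from $\mu$ by more than $\eta\mu/2+\beta H$ with probability at most $2e^{-\eta H/6}$. Hence, with probability at least $1/2$ the following hold for all classes, groups, times $t\le T$, and intervals $I=[s,t)$. Sums range over the jobs of the class.
\begin{enumerate}
\item[(E1)] If $t$ is wide, then $(1-2\eta)N(t)\le U(t)\le N(t)$.
\item[(E2)] $U_h(I)\le N_h(I)+2^{h+1}H$.
\item[(E3)] $\sum_{j\text{ unmarked},\,r_j<s}|B_j\cap I|\le\sum_{r_j<s}\mathbb E|B_j\cap I|+2bH$.
\item[(E4)] $\sum_{s\le r_j<t}|B_j\cap I|\le\sum_{s\le r_j<t}\mathbb E|B_j\cap I|+\eta bX(t)+2bH$.
\item[(E5)] At most $(1+\eta/2)X(t)+H$ jobs have $r_j\le t<e_j$.
\end{enumerate}
For (E1)--(E3) we use that marking reduces the mean by the factor $1-\eta$. For (E4) we apply the bound to the sum of the variables $|B_j\setminus I|=p_j-|B_j\cap I|$, whose mean is at most $2bX(t)$. These are polynomially many Chernoff bounds on explicitly given distributions. So an outcome that satisfies them can also be found deterministically, with pessimistic estimators~\cite{Raghavan}.

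We now build a fractional schedule for the class in three parts.

\paragraph{Unmarked jobs in wide slots.}
Each unmarked job runs in all wide slots of $B_j$.

\paragraph{Unmarked jobs in narrow slots.}
For each $h$, let $q_h(0):=0$ and
\[\varphi_h(t):=\min\{N_h(t),\ q_h(t)+U_h(t)\},\qquad q_h(t+1):=q_h(t)+U_h(t)-\varphi_h(t).\]
Then $q_h(t)=\max_{s\le t}\bigl(U_h([s,t))-N_h([s,t))\bigr)$, which lies in $[0,2^{h+1}H]$ by (E2). So for every interval $I$,
\begin{equation}\label{eq:track}
|\varphi_h(I)-U_h(I)|\le2^{h+1}H.
\end{equation}
For each unmarked job of group $h$ we form a task with due date $e_j$, whose size is the number of narrow slots in $B_j$. We schedule these tasks by Lemma~\ref{lem:queue} with capacities $\varphi_h$. They use only narrow slots, so no job exceeds one unit in a slot.

\paragraph{Marked jobs.}
Let $\varphi_*(t):=N(t)-U(t)$ for wide $t$ and $\varphi_*(t):=N(t)-\sum_h\varphi_h(t)$ for narrow $t$. By (E1), and since $\sum_hN_h(t)=N(t)$ for narrow $t$, we have $0\le\varphi_*(t)\le2\eta m+\Lambda$. We schedule the marked jobs by Lemma~\ref{lem:queue} with capacities $\varphi_*$ and due dates $e_j$.

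\subsection{Analysis}

\begin{lemma}\label{lem:overdue}
In the fractional schedule for all classes, at each time $t\le T$ at most $(1+2\eta)\bar X(t)+\Delta$ jobs with $r_j\le t$ are unfinished, where $\Delta=O(\eps m+L^5/\eps^2)$.
\end{lemma}
\begin{proof}
Fix a class and an interval $I=[s,t)$. The tasks of group $h$ with $r_j\ge s$ and $e_j\le t$ have total size at most $U_h(I)$. By \eqref{eq:track}, Lemma~\ref{lem:queue} applies with $H_t=2H$ and $M=\Lambda$. So $O(\Lambda)$ tasks per group are overdue at any time.

For the marked jobs, we use \eqref{eq:track} with $\sum_h2^{h+1}\le4b$, and then (E3) and (E4):
\[\varphi_*(I)\ \ge\ N(I)-\sum_{j\text{ unmarked}}|B_j\cap I|-4bH\ \ge\sum_{\substack{j\text{ marked}\\ s\le r_j<t}}|B_j\cap I|-b\bigl(\eta X(t)+8H\bigr).\]
A job with $r_j\ge s$ and $e_j\le t$ has $|B_j\cap I|=p_j$. So Lemma~\ref{lem:queue} applies with $H_t=\eta X(t)+8H$, and at most $\eta X(t)+O(\eta m+\Lambda)$ marked jobs are overdue.

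The unfinished jobs that are not overdue are counted in (E5). In total, the class has at most $(1+2\eta)X(t)+O(\eta m+L\Lambda)$ unfinished jobs. Summing over the classes gives $\Delta=O(L\eta m+L^2\Lambda)=O(\eps m+L^5/\eps^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $d_j$ be the first integral time at which $j$ is finished in the fractional schedule. At most $\Delta$ jobs are unfinished at time $T$. They can be run one after the other by time $2T$, which we take as their deadline. By flow integrality we can meet these deadlines with integral preemptions. We then compact the schedule.

Now at most $(1+2\eta)\bar X(t)+\Delta$ jobs are alive in slot $t$. Jobs wait only in slots with $m$ busy machines, and there are at most $p(J)/m$ such slots. Since $m\ge\bar N(t)$, at most $(1+2\eta)\bar X(t)-\bar N(t)+\Delta$ jobs wait in each of them. The total flow time is $p(J)$ plus the total waiting time. As $\bar X(t)\ge\bar N(t)$ for all $t$, it is at most
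\[p(J)+\sum_t\bigl((1+2\eta)\bar X(t)-\bar N(t)\bigr)+\Delta\cdot\frac{p(J)}m\ \le\ \Bigl(1+2\eta+\frac\Delta m\Bigr)\mathrm{LP}.\qedhere\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ARW23} A. Armbruster, L. Rohwedder, and A. Wiese. A PTAS for minimizing weighted flow time on a single machine. STOC 2023.
\bibitem{ARW24} A. Armbruster, L. Rohwedder, and A. Wiese. Simpler constant factor approximation algorithms for weighted flow time -- now for any $p$-norm. SODA 2024. arXiv:2308.06209.
\bibitem{ARW25} A. Armbruster, L. Rohwedder, and A. Wiese. A $(2+\eps)$-approximation algorithm for the general scheduling problem in quasipolynomial time. arXiv:2511.16536, 2025.
\bibitem{Bansal} N. Bansal. Minimizing flow time on a constant number of machines with preemption. \emph{Oper. Res. Lett.} 33, 2005.
\bibitem{BB} N. Bansal and J. Batra. Non-uniform geometric set cover and scheduling on multiple machines. SODA 2021.
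\bibitem{BC} N. Bansal and H.-L. Chan. Weighted flow time does not admit $O(1)$-competitive algorithms. SODA 2009.
\bibitem{BK} N. Bansal and J. Kulkarni. Minimizing flow-time on unrelated machines. STOC 2015. arXiv:1401.7284.
\bibitem{BP} N. Bansal and K. Pruhs. The geometry of scheduling. \emph{SIAM J. Comput.} 43, 2014.
\bibitem{BGK} J. Batra, N. Garg, and A. Kumar. Constant factor approximation algorithm for weighted flow time on a single machine in pseudo-polynomial time. FOCS 2018.
\bibitem{CK} C. Chekuri and S. Khanna. Approximation schemes for preemptive weighted flow time. STOC 2002.
\bibitem{DLY} J. Du, J. Y.-T. Leung, and G. H. Young. Minimizing mean flow time with release time constraint. \emph{Theoret. Comput. Sci.} 75, 1990.
\bibitem{FKL} U. Feige, J. Kulkarni, and S. Li. A polynomial time constant approximation for minimizing total weighted flow-time. SODA 2019.
\bibitem{GK} N. Garg and A. Kumar. Minimizing average flow-time: upper and lower bounds. FOCS 2007.
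\bibitem{GKM} N. Garg, A. Kumar, and V. N. Muralidhara. Minimizing total flow-time: the unrelated case. ISAAC 2008.
\bibitem{Horn} W. A. Horn. Some simple scheduling algorithms. \emph{Naval Res. Logist. Quart.} 21, 1974.
\bibitem{Lawler} E. L. Lawler. A dynamic programming algorithm for preemptive scheduling of a single machine to minimize the number of late jobs. \emph{Ann. Oper. Res.} 26, 1990.
\bibitem{LR} S. Leonardi and D. Raz. Approximating total flow time on parallel machines. STOC 1997, and \emph{J. Comput. Syst. Sci.} 73, 2007.
\bibitem{Lindermayr} A. Lindermayr. Weighted flow time does not admit constant-competitive randomized algorithms. arXiv:2611.30319, 2026.
\bibitem{McN} R. McNaughton. Scheduling with deadlines and loss functions. \emph{Management Sci.} 6, 1959.
\bibitem{Moseley} B. Moseley. Scheduling to approximate minimization objectives on identical machines. ICALP 2019.
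\bibitem{Raghavan} P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{J. Comput. Syst. Sci.} 37, 1988.
\bibitem{RW} L. Rohwedder and A. Wiese. A $(2+\eps)$-approximation algorithm for preemptive weighted flow time on a single machine. STOC 2021.
\bibitem{SW} P. Schuurman and G. J. Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. \emph{J. Sched.} 2, 1999.
\end{thebibliography}
\end{document}
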